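\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\der}{der}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cube}[1]{\{0,1\}^{#1}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\LExt}{\mathrm{LExt}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\Br}{\mathrm{Break}}

\title{Quadratic Extractors for Logarithmic Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quadratic source on $\F_2^n$ is the image of a uniform string under a map of degree two. Chandrasekaran, Goodman and Zuckerman recently constructed an explicit extractor for such sources with min-entropy $\log^C n$, for a large constant $C$. We lower the entropy requirement to $O(\log n)$ for every constant error. This is optimal up to the constant factor, and matches what is known for affine sources. More generally, we extract $m$ bits with error $\epsilon$ from min-entropy $\poly(m/\epsilon)\cdot\log n$. The proof rests on a regularity lemma and a linear seeded condenser for quadratic maps, each of which loses only a constant factor.
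\end{abstract}

\section{Introduction}

An extractor turns a defective source of randomness into nearly uniform bits. The randomness in a source $X$ is measured by its \emph{min-entropy} $H_\infty(X)=-\log\max_x\Pr[X=x]$.

\begin{definition}[Extractor]
A function $\Ext:\cube n\to\cube m$ is an extractor with error $\epsilon$ for a class of sources if $\Ext(X)$ is within statistical distance $\epsilon$ of uniform for each $X$ in the class. It is \emph{explicit} if it can be computed in time $\poly(n)$.
\end{definition}

Min-entropy alone does not make extraction possible, so the class must have some structure. For each natural class, the basic question is how little entropy an explicit extractor needs.

\paragraph*{Algebraic Sources}
A \emph{polynomial source} \cite{DGW09} has the form $f(U_s)$, where $f:\F_2^s\to\F_2^n$ has low degree, $U_s$ is uniform and $s$ is arbitrary. Degree one gives \emph{affine sources}, and degree at most two gives \emph{quadratic sources}. For affine sources, the entropy requirement of explicit extractors went from polylogarithmic \cite{Li16} to almost logarithmic \cite{CGL21,CL22}. Li \cite{Li23} then reached $O(\log n)$, with one output bit and constant error.

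Quadratic sources are harder. They cannot be reduced in a black-box way to affine or even sumset sources (see \cite{ACG22,CGG24,CGZ26}), and the first extractor for them needed entropy $n-o(\log n)$ \cite{CGG24}. The best result so far is due to Chandrasekaran, Goodman and Zuckerman.

\begin{theorem}[\cite{CGZ26}]\label{thm:cgz}
For some constant $C$ and all $k\ge\log^Cn$, there is an explicit extractor for quadratic sources of min-entropy $k$ with $k^{\Omega(1)}$ output bits and error $n^{-\Omega(1)}$.
\end{theorem}

We remove the gap between affine and quadratic sources in the entropy requirement.

\begin{theorem}[Quadratic extractors for logarithmic entropy]\label{thm:main}
There is an absolute constant $C$ such that for all $n\ge2$, $m\ge1$ and $0<\epsilon\le1/2$, there is an explicit extractor $\Ext:\F_2^n\to\cube m$ with error $\epsilon$ for quadratic sources of min-entropy
\[
k\ge(m/\epsilon)^C\log n .
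\]
In particular, min-entropy $O(\log n)$ suffices for constant $m$ and $\epsilon$.
\end{theorem}

The dependence on $n$ is optimal. Every Boolean function on $\F_2^n$ is constant on an affine subspace of dimension $\log n-O(1)$, as one sees by repeatedly intersecting its larger preimage with a shift of itself.

The new range in Theorem~\ref{thm:main} runs from $k=O(\log n)$ up to the threshold of Theorem~\ref{thm:cgz}. To our knowledge, not even an explicit disperser was known there. Above that threshold, Theorem~\ref{thm:cgz} has smaller error, and we simply invoke it. We do not match the error $2^{-\Omega(k)}$ or output length $\Omega(k)$ of a random function. At logarithmic entropy, both are open even for affine sources.

\paragraph*{Complexity-Theoretic Sources}
A source is \emph{$2$-local} if each of its bits is a function of two hidden uniform bits. Such sources are quadratic, and the previous best bound for them also came from Theorem~\ref{thm:cgz}.

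\begin{corollary}[$2$-local sources]
For every constant $\epsilon>0$, there is an explicit extractor with error $\epsilon$ for $2$-local sources of min-entropy $O(\log n)$.
\end{corollary}

\section{Notation}

Logarithms are in base two. Vector spaces are over $\F_2$ unless stated otherwise. The rank of an affine map is the rank of its linear part. We write $\partial_vF(u)=F(u+v)+F(u)$. A bilinear form \emph{vanishes on} a subspace $U$ if it is zero on $U\times U$. All implicit constants are absolute. We assume that $n$ is sufficiently large, since for bounded $n$ a large $C$ makes Theorem~\ref{thm:main} vacuous.

\section{Proof Overview}

As in \cite{CZ19,Li16,CGZ26}, we map the source to $N=\poly(n)$ bits, most of which are almost $t$-wise independent. As in \cite{BDT17,CGL21}, we leave so few bad bits that majority extracts from them. For this overview, let $t$ be constant.

Parities of the good bits must have bias below $N^{-t}$. So each bit is computed from a block of $M\gg t\log N$ linear functions of the source. The whole source has entropy only $O(M)$, and hence each step of the analysis may lose only a constant factor. The quadratic conditioning, structure theorem and rank combiner of \cite{CGZ26} all lose polynomial factors, and we replace them.

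\subsection{From quadratic blocks to affine blocks}

Quadratics whose nonzero combinations all have rank $\gg M$ behave like fresh uniform bits. The usual way to reach this situation is to remove low-rank combinations one at a time. For $M$ quadratics, this can cost $M^2$ linear constraints.

We show that $O(M)$ constraints suffice if $2^{\eta M}$ low-rank combinations may remain, for any constant $\eta>0$. The blocks involved in a parity can then be treated as an affine source, at the price of a sum over $2^{\eta M}$ quadratic phases (Section~\ref{sec:structure}). A correlation breaker with exponentially small error absorbs this sum (Section~\ref{sec:cb}).

\subsection{Blocks that survive restriction}

The $O(M)$ constraints outnumber the bits of a block, so they could destroy its entropy. We therefore need \emph{robust} blocks, whose quadratic parts stay almost independent on every subspace of codimension $O(M)$. They must be selected by a seed much shorter than $M$, with failure probability exponentially small in the seed length. Constructing them is the main task (Section~\ref{sec:cond}).

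We concatenate many small pieces, each with its own seed of length $O(\log\log n)$. Progress is measured by a strictly convex relaxation of robustness. Its minimizer identifies one subspace such that any new piece with high rank on that subspace increases the potential. Thus a piece has to succeed on a single subspace, which is fixed before its seed is drawn.

The piece must also keep its rank after adding any combination of the earlier pieces. There are too many combinations for a union bound. We handle them by lifting kernel vectors to their low-degree monomials, which makes the question linear.

\section{Preliminaries}

\subsection{Definitions}

\begin{definition}[Systems and robustness]
A \emph{system} $B$ on $V$, indexed by a vector space $\Lambda$, is a linear map $\lambda\mapsto B_\lambda$ from $\Lambda$ to the bilinear forms on $V$. The \emph{forms of $B$} are the elements of its image, and $\dim B$ is the dimension of that image. Restricting each form to $U\times U$ gives the system $B|_U$. We call $B$ \emph{$(r,e)$-robust} if $\dim B|_U\ge e$ for every subspace $U$ of codimension at most $r$.
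\end{definition}

The system of a quadratic map $f:V\to\F_2^n$ is $B_\lambda(u,v)=\lambda\cdot\partial_u\partial_vf$. The restriction of $f$ to any coset of $U$ has system $B|_U$. For a matrix $A$, let $AB$ be the system $c\mapsto B_{c^\top A}$; this is the system of $Af$. Recall that a quadratic polynomial whose bilinear form has rank $r$ has bias at most $2^{-r/2}$.

\begin{definition}[NOBF source]
A distribution on $\cube N$ is a \emph{$(q,t)$-NOBF source} if it becomes $t$-wise independent after deleting some set of at most $q$ coordinates.
\end{definition}

\begin{definition}[Advice correlation breaker]
A function $\CB:\cube n\times\cube d\times\cube a\to\cube m$ is a \emph{$(t,k,\epsilon)$-correlation breaker} if the following holds. Let $(X^0,\dots,X^t)$ be independent of $(Y^0,\dots,Y^t)$, with $H_\infty(X^0)\ge k$ and $Y^0$ uniform. Let $\alpha^0\notin\{\alpha^1,\dots,\alpha^t\}$. Then $\CB(X^0,Y^0,\alpha^0)$ is $\epsilon$-close to uniform given $(\CB(X^j,Y^j,\alpha^j))_{j\in[t]}$. It is \emph{strong} if this remains true given all the $Y^j$.
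\end{definition}

\subsection{Results from Prior Work}

\begin{lemma}[Lossless rank condenser \cite{GR08}]\label{lem:gr}
Let $n,r\ge1$, $0<\delta<1$ and $h=\lceil\log(nr^2/\delta)\rceil$. There are explicit matrices $P_y\in\F_2^{rh\times n}$, $y\in\cube h$, such that for each linear map $\pi$ on $\F_2^n$ of rank at most $r$, with probability at least $1-\delta$ the row space of $P_y$ is mapped onto the image of $\pi$.
\end{lemma}

Here $P_y$ is the matrix $(y^{ij})_{i\le r,j\le n}$ over $\F_{2^h}$, written in bits. It is injective on $(\ker\pi)^\perp$ for all but $nr^2$ values of $y$.

For a system $B$, let $\der(h)=\dim\{B_\lambda(h,\cdot):\lambda\in\Lambda\}$. This is the derivative entropy of \cite{CGZ26}.

\begin{theorem}[Slice rank and analytic rank \cite{Lam24}]\label{thm:ark}
There is $c_0>0$ such that every $(\kappa,\kappa)$-robust system on $V$ satisfies $\E_{h\in V}2^{-\der(h)}\le2^{1-c_0\kappa}$.
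\end{theorem}

Indeed, the left side is $2^{-a}$, where $a$ is the analytic rank of the trilinear form $B$. By \cite[Theorem 1.2]{Lam24}, this form vanishes on a product of subspaces $\Lambda'\times U_1\times U_2$ whose codimensions sum to $O(a+1)$. Robustness, applied to $U_1\cap U_2$, shows that the sum is at least $\kappa$.

\begin{theorem}[{\cite[Theorem 5.2]{Li23}}]\label{thm:li}
For some constant $C$ and all $d\ge C(a+\log(n/\epsilon))$, there is an explicit strong $(1,d,\epsilon)$-correlation breaker $\cube n\times\cube d\times\cube a\to\cube{\Omega(d)}$.
\end{theorem}

Standard alternating extraction extends this to many tamperings (compare \cite[Section 8]{Li17}). We give the argument in Appendix~\ref{app}.

\begin{corollary}\label{cor:cb}
For some constant $C$ and all $n\ge d\ge Ct^2(a+\log(nt/\epsilon))$, there is an explicit $(t,d,\epsilon)$-correlation breaker $\cube n\times\cube d\times\cube a\to\{0,1\}$.
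\end{corollary}

\begin{theorem}[Constant-degree dispersers \cite{Zuc07}; see \cite{BDT17}]\label{thm:disp}
For each constant $\beta>0$ there are constants $D,C$ such that, for all large $\ell$, there is an explicit $\Gamma:[N]\times[D]\to\cube\ell$ with $2^\ell\le N\le2^{C\ell}$ and the following property. For any set of density at most $2^{-\beta\ell}$ in $\cube\ell$, at most $N^{0.1}$ indices $i$ have all of $\Gamma(i,1),\dots,\Gamma(i,D)$ in the set.
\end{theorem}

\begin{fact}[\cite{AGM03}]\label{fact:agm}
If every nonempty parity of at most $t$ out of $N$ random bits has bias at most $\delta$, then the bits are $2N^t\delta$-close to $t$-wise independent.
\end{fact}

\begin{theorem}[\cite{DGJSV10}]\label{thm:half}
For $0<\delta\le1/2$ and every halfspace $H\subseteq\cube N$, there is a real polynomial $p\ge\mathbf1_H$ of degree $O(\delta^{-2}\log^2(1/\delta))$ with $\E p\le\Pr[H]+\delta$ under the uniform distribution.
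\end{theorem}

\subsection{A Convex Potential}\label{sec:pot}

This subsection works over any finite field. A \emph{weighting} of $V$ is a function $\xi:V\to[0,\infty)$ such that $\{\xi\le\alpha\}$ is a subspace for each $\alpha\ge0$. A basis $(e_i)$ is \emph{adapted} to $\xi$ if each of these subspaces is spanned by basis vectors. In that case
\[
\xi\Big(\sum_ic_ie_i\Big)=\max\{\xi(e_i):c_i\ne0\}
\]
for nonzero vectors. Conversely, any nonnegative values on a basis define a weighting by this formula. The quantity $\|\xi\|^2=\sum_i\xi(e_i)^2$ does not depend on the adapted basis, and $\codim\{\xi\le\gamma\}\le\|\xi\|^2/\gamma^2$. Any two weightings have a common adapted basis, because any two flags do.

\begin{definition}[Covers]
A \emph{cover} of a system $B$ is a pair of weightings $\zeta$ of $\Lambda$ and $\xi$ of $V$ such that
\[
B_\lambda(u,v)\ne0\quad\Longrightarrow\quad\zeta(\lambda)+\xi(u)+\xi(v)\ge1 .
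\]
For $w>0$, its \emph{cost} is $w\|\zeta\|^2+\|\xi\|^2$. Let $\Phi_w(B)$ be the least cost of a cover.
\end{definition}

It suffices to check the cover condition on adapted bases. So the covers adapted to given bases form a closed convex set of weight vectors. There are finitely many bases, and hence the minimum is attained.

\begin{lemma}\label{lem:pot}
\begin{enumerate}
\item For every subspace $U\subseteq V$, we have $\Phi_w(B)\le w\dim B|_U+\codim U$.
\item Let $(\zeta,\xi)$ be an optimal cover and $(\zeta',\xi')$ any cover. In common adapted bases $(\lambda_i)$ and $(e_i)$, the cost of $(\zeta',\xi')$ is at least
\[
\Phi_w(B)+w\sum_i(\zeta'(\lambda_i)-\zeta(\lambda_i))^2+\sum_i(\xi'(e_i)-\xi(e_i))^2 .
\]
In particular, the optimal cover is unique.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\xi$ be the indicator of $V\setminus U$, and let $\zeta(\lambda)$ indicate that $B_\lambda$ does not vanish on $U$. For (2), the optimal cover is the point $p$ of least Euclidean norm in a convex set that contains the other cover $p'$. Hence $\langle p,p'-p\rangle\ge0$, which gives $\|p'\|^2\ge\|p\|^2+\|p'-p\|^2$.
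\end{proof}

\begin{lemma}[Increment]\label{lem:inc}
Let $B'$ be indexed by $\Lambda'$, and let $B$ be its restriction to an index subspace $\Lambda$ of codimension $g$. Then $\Phi_w(B')\ge\Phi_w(B)$.

Moreover, let $0<\gamma<1/4$, let $(\zeta,\xi)$ be the optimal cover of $B$, and put $U=\{\xi\le\gamma\}$. If $\rank(B'_\lambda|_U)\ge2wg/\gamma^2$ for all $\lambda\in\Lambda'\setminus\Lambda$, then
\[
\Phi_w(B')\ge\Phi_w(B)+(1-4\gamma)^2wg .
\]
\end{lemma}

\begin{proof}
Let $(\zeta',\xi')$ be optimal for $B'$. Choose a basis adapted to $\zeta'$ that consists of a basis of $\Lambda$ and vectors $\lambda_1,\dots,\lambda_g\notin\Lambda$. The pair $(\zeta'|_\Lambda,\xi')$ covers $B$. So for a basis $(e_i)$ adapted to $\xi$ and $\xi'$, Lemma~\ref{lem:pot} gives
\[
\Phi_w(B')\ge\Phi_w(B)+w\sum_{j=1}^g\zeta'(\lambda_j)^2+\sum_i(\xi'(e_i)-\xi(e_i))^2 .
\]
This proves the first claim. It also proves the second if every $\zeta'(\lambda_j)\ge1-4\gamma$.

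Otherwise some $B'_{\lambda_j}$ vanishes on $U'=U\cap\{\xi'\le2\gamma\}$. Its rank on $U$ is at most $2\dim(U/U')$. Hence at least $wg/\gamma^2$ basis vectors satisfy $\xi(e_i)\le\gamma$ and $\xi'(e_i)>2\gamma$, and the last sum is at least $wg$.
\end{proof}

\section{Structure Theorem}\label{sec:structure}

We first show that if a system has many low-rank forms, then one cheap restriction lowers its dimension substantially.

\begin{lemma}\label{lem:count}
Let $M\ge1$ be an integer, $0<\eta\le1$ and $\dim B=e\le M$. Suppose that more than $2^{\eta M}$ forms of $B$ have rank at most $6M$. Then some subspace $U$ of codimension $O(M/\eta^4)$ satisfies $\dim B|_U\le e-\eta M/8$.
\end{lemma}

\begin{proof}
Index the forms bijectively by $\F_2^e$, and let $\mathcal L\subseteq\F_2^e$ be the set of those with rank at most $6M$. Put $J=\lceil24M/\eta\rceil$. Over $\overline{\F}_2$, let $Z$ be the variety of all $\lambda$ with $\rank B_\lambda<J$, and let $z=\dim Z$.

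\paragraph{The variety is large.}
The $J\times J$ minors of $B_\lambda$ cut out $Z$. They have degree $J$ and vanish to order at least $J-6M$ at each point of $\mathcal L$. Take $e-z$ generic linear combinations of them. Their common zero set has dimension $z$, since a component of larger dimension is not contained in $Z$ and is therefore cut by the next combination.

Now add $z$ generic combinations of the polynomials $\lambda_i^2-\lambda_i$. For the same reason, the resulting $e$ equations have finitely many solutions. Every point of $\mathcal L$ is a solution, with intersection multiplicity at least the product of the orders of vanishing. B\'ezout's theorem (see \cite[Sections 12.3--12.4]{Ful98} for both facts) gives
\[
|\mathcal L|\,(J-6M)^{e-z}\le J^{e-z}\,2^z .
\]
Thus $2^{\eta M}<2^z(1-\eta/4)^{-M}\le2^{z+\eta M/2}$, and so $z>\eta M/2$.

\paragraph{Passing to a tangent space.}
On a component of $Z$ of dimension $z$, take a point $\lambda$ of maximal rank $\rho<J$. Choose row and column bases in which $B_\lambda=\mathrm{diag}(I_\rho,0)$. The minor that borders $I_\rho$ with row $i$ and column $j$ vanishes on the component, and its differential at $\lambda$ is $\mu\mapsto(B_\mu)_{ij}$. So for each $\mu$ in the tangent space, $B_\mu$ vanishes on the intersection of the left and right kernels of $B_\lambda$. The tangent space has dimension at least $z$, and the intersection has codimension at most $2J$.

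\paragraph{Returning to $\F_2$.}
Both spaces are defined over some finite field $\F_q$. Put $w=8J/(\eta M)$. Over $\F_q$, Lemma~\ref{lem:pot} gives
\[
\Phi_w(B)\le w(e-\eta M/2)+2J=w(e-\eta M/4).
\]
The Frobenius map preserves covers and their costs, so it fixes the unique optimal cover $(\zeta,\xi)$. With $\gamma=\eta/32$, the subspaces $T=\{\zeta<1-2\gamma\}$ and $U=\{\xi\le\gamma\}$ are therefore defined over $\F_2$.

Every form indexed by $T$ vanishes on $U$. From $(1-4\gamma)\codim T\le e-\eta M/4$ we get $\codim T\le e-\eta M/8$. Finally, $\codim U\le wM/\gamma^2=O(M/\eta^4)$.
\end{proof}

\begin{theorem}[Structure theorem]\label{thm:structure}
There is a constant $C_1\ge1$ with the following property. Let $1\le b\le M$ be integers, and let $F:V\to\F_2^p$ be a quadratic map whose system has dimension at most $M$. Then there is a subspace $U$ of codimension at most $C_1M(M/b)^5$ such that each coset $\Omega$ of $U$ admits an affine map $\widehat F$ into $\F_2^p$ satisfying:
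\begin{enumerate}
\item The image of $\widehat F$ contains $F(\Omega)$.
\item For each $\phi:\F_2^p\to\{\pm1\}$ that depends on at most $M$ linear forms,
\[
\Big|\E_{u\in\Omega}\phi(F(u))\Big|\le2^b\max_{\deg Q\le2}\Big|\E_v\phi(\widehat F(v))(-1)^{Q(v)}\Big|+2^{-M}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B$ be the system of $F$. Apply Lemma~\ref{lem:count} with $\eta=b/M$ for as long as its hypothesis holds. This takes at most $8/\eta$ rounds. It yields a subspace $U$ of the stated codimension such that at most $2^b$ forms of $B|_U$ have rank at most $6M$.

Identify $\Omega$ with $U$. Choose quadratics $q=(q_1,\dots,q_e)$ on $U$ whose bilinear forms are a basis for the forms of $B|_U$. Then $F(u)=\widehat F(u,q(u))$ for an affine map $\widehat F$ on $U\times\F_2^e$, which gives (1). Also,
\[
\E_u\phi(F(u))=\sum_{\mu\in\F_2^e}\ \E_{u,y}\phi(\widehat F(u,y))(-1)^{\mu\cdot(y+q(u))}.
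\]
The terms in which $\mu\cdot q$ has rank at most $6M$ account for the first summand in (2). The function $\phi\circ\widehat F$ has Fourier $\ell_1$-norm at most $2^{M/2}$, so each other term is at most $2^{M/2-3M}$ in absolute value. There are at most $2^M$ such terms.
\end{proof}

\section{Correlation Breaking Against Quadratic Phases}\label{sec:cb}

Theorem~\ref{thm:structure} calls for bits whose parities, on affine inputs, are uncorrelated with quadratics. We adapt the affine correlation breaker of Chattopadhyay and Liao \cite{CL22}. The main change is that part of the input goes into the advice, so that the input can be told apart from its own shift.

\begin{lemma}\label{lem:break}
Let $b$ be sufficiently large and $1\le T\le b$. There are lengths $b\le m_1,\dots,m_4=O(T^4b)$ and an explicit Boolean function $\Br(\alpha;x_1,\dots,x_4)$, with $\alpha\in\cube b$ and $x_a\in\F_2^{m_a}$, such that the following holds.

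Let $1\le T'\le T$, let $\alpha^1,\dots,\alpha^{T'}$ be distinct, and let $x^i=(x^i_1,\dots,x^i_4)$ be affine maps on a common space $V$. Suppose that $x^1_a$ has rank at least $0.99m_a$ for each $a\in[4]$. Then for every $Q$ of degree at most two,
\[
\Big|\E_u(-1)^{Q(u)+\sum_i\Br(\alpha^i;x^i(u))}\Big|\le2^{-b/3}.
\]
\end{lemma}

\begin{proof}
Let $d=CT^2b$ for a large integer constant $C$, and set
\[
m_1=b,\qquad m_2=100d,\qquad m_3=300Td,\qquad m_4=1000T^2d .
\]
Corollary~\ref{cor:cb} gives a $(2T,d,2^{-b})$-correlation breaker $\CB$ with source length $m_3$, seed length $d$ and advice length $2b$.

Read $y\in\F_2^{m_2}$ as a pair $y_1,y_2\in\F_{2^{50d}}$. For $x\in\F_2^{m_4}$, let $\LExt(x,y)$ be the first $d$ bits of $y_2\sum_jx_jy_1^{j-1}$. This is linear in $x$. For $x\ne0$, it is zero with probability at most $2^{-d}+m_42^{-50d}$. So on a subspace $E$ of dimension at least $10d$, its rank $r_y$ satisfies $\E_y2^{-r_y}\le2^{-d}+2^{-9d}$. Hence
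\begin{equation}\label{eq:onto}
\Pr_y[\LExt(E,y)\ne\F_2^d]\le2^{-8d}.
\end{equation}
Define
\[
\Br(\alpha;x_1,\dots,x_4)=\CB\big(x_3,\ \LExt(x_4,x_2),\ (\alpha,x_1)\big).
\]

\paragraph{Cauchy--Schwarz.}
The square of the expectation in the lemma equals
\[
\E_v\E_u(-1)^{\partial_vQ(u)+\sum_i\Br(\alpha^i;x^i(u))+\sum_i\Br(\alpha^i;x^i(u+v))}.
\]
With probability at least $1-2^{-0.99b}$, the vector $\partial_vx^1_1$ is nonzero. Fix such a $v$. The exponent now consists of an affine function and $2T'$ copies of $\Br$ with affine inputs. We denote these inputs by $x^1,\dots,x^{2T'}$. For every $u$, the advice $(\alpha^1,x^1_1(u))$ differs from the advice of every other copy.

\paragraph{Affine conditioning.}
Let $V_1$ be the common kernel of the linear parts of $\partial_vQ$ and of all $x_1^i$ and $x_2^i$. Let $V_2\subseteq V_1$ be the subspace on which the linear parts of all $x_3^i$ vanish as well. Write $V_1=V_2\oplus V_3$. Sample $u=u_0+u_2+u_3$, with $u_0\in V$, $u_2\in V_2$ and $u_3\in V_3$ uniform and independent.

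The rank of $x_4^1$ on $V_2$ is at least $0.99m_4-1-2T(m_1+m_2+m_3)\ge10d$. The string $x_2^1(u_0)$ has min-entropy at least $m_2-d$. By \eqref{eq:onto}, except with probability $2^{-7d}$ over $u_0$, the seed $\LExt(x_4^1,x_2^1)$ is a surjective affine function of $u_2$. Fix such a $u_0$. This fixes $\partial_vQ$ and all advice strings.

Each seed $\LExt(x_4^i,x_2^i)$ is now an affine function of $u_2$ plus a linear function of $u_3$. Condition on the values of the latter functions. Then the seeds depend only on $u_2$, and the first seed is uniform. The sources $x_3^i$ depend only on $u_3$, and the first has min-entropy at least $0.99m_3-1-2T(m_1+m_2+d)\ge d$. So $\CB$ bounds the conditional bias by $2^{1-b}$.

Altogether, the square is at most $2^{-0.99b}+2^{-7d}+2^{1-b}\le2^{-2b/3}$.
\end{proof}

\section{Robust Condensers}\label{sec:cond}

The goal of this section is the following theorem. Its essential feature is that the seed length does not grow with $K$ or $M$.

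\begin{theorem}[Robust condenser]\label{thm:cond}
There are constants $C_2\ge1$ and $c_2>0$, and a length $\ell=\ell(n)=O(\log n)$, such that the following holds. Let $1\le K\le(\log n)^{1/100}$, let $M$ be an integer with $\log n\le M\le K\log n$, and put $\kappa=\lceil C_2K^5\log n\rceil$. There are explicit matrices $A_\sigma\in\F_2^{M\times n}$, $\sigma\in\cube\ell$, with these properties.
\begin{enumerate}
\item If $B$ is a $(\kappa,\kappa)$-robust system indexed by $\F_2^n$ and $\dim B\le\log^4n$, then $A_\sigma B$ is $(K\log n,\,0.99M)$-robust with probability at least $1-n^{-c_2}$.
\item If $E\subseteq\F_2^n$ is a subspace of dimension at least $2\kappa$, then $\dim A_\sigma E\ge0.99M$ with probability at least $1-n^{-c_2}$.
\end{enumerate}
\end{theorem}

Throughout the section, $R=\lfloor(\log n)^{1/12}\rfloor$.

\subsection{Small pieces}

We start with a variant of the rank combiners of \cite{CGZ26}. It applies only to maps with a small domain, but it guarantees injectivity.

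\begin{lemma}\label{lem:piece}
For $n'\le\log^6n$ and $g\le R$, one can construct in time $\poly(n)$ matrices $W_\tau\in\F_2^{g\times n'}$, indexed by strings $\tau$ of length $O(\log\log n)$, with the following property.

Let $\lambda\mapsto\Psi_\lambda$ be a linear map from $\F_2^{n'}$ to $\mathrm{Hom}(Y,Z)$, where $1\le\dim Y\le R$. Suppose that $\dim\{\Psi_\lambda y:\lambda\in\F_2^{n'}\}\ge3R^2$ for all $y\ne0$. Then with probability at least $1-R^{-2}$, the map $\Psi_{c^\top W_\tau}$ is injective for every nonzero $c\in\F_2^g$.
\end{lemma}

\begin{proof}
We first find $\rho:Z\to\F_2^{3R}$ such that $\pi(\lambda)=\rho\Psi_\lambda$ maps onto $\mathrm{Hom}(Y,\F_2^{3R})$. Choose the linear map $\rho$ at random. Surjectivity fails only if some nonzero tuple $(y_1,\dots,y_{3R})$ satisfies $\sum_i\rho_i(\Psi_\lambda y_i)=0$ for all $\lambda$. By hypothesis, this has probability at most $2^{-3R^2}$ for each tuple. There are fewer than $2^{3R^2}$ tuples, so $\rho$ exists.

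Take $P_y$ from Lemma~\ref{lem:gr} with input length $n'$, rank $3R^2$ and error $R^{-2}/2$. It has $n''\le R^3$ rows. Except with probability $R^{-2}/2$, the map $\mu\mapsto\pi(\mu^\top P_y)$ is still surjective.

Let $P$ be a power of two in $[2R^7,4R^7]$. For $j\le R$ and a linear surjection $\pi':\F_2^{n''}\to\F_2^{3R\times j}$, say that a matrix $H\in\F_2^{g\times n''}$ \emph{fails} if $\pi'(c^\top H)$ has a nonzero kernel for some $c\ne0$. A random matrix fails with probability at most $2^{g+j-3R}\le2^{-R}$. Among $P$ random matrices, at least $R^5$ fail with probability at most $(P2^{-R})^{R^5}\le2^{-4R^5}$. There are at most $R2^{3R^5}$ choices of $\pi'$. So there are $H_1,\dots,H_P$ of which fewer than $R^5$ fail for each $\pi'$. Exhaustive search finds them in time $2^{O(R^{11})}\le\poly(n)$.

Set $W_{(y,i)}=H_iP_y$. The failure probability is at most $R^{-2}/2+R^5/P\le R^{-2}$.
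\end{proof}

\subsection{High rank modulo earlier pieces}

The next lemma shows that these pieces keep their rank modulo a subspace whose dimension is proportional to the robustness of the whole system.

\begin{lemma}\label{lem:offset}
There is a constant $C_3$ such that the following holds. Let $1\le\Theta\le R^{1/3}$, let $1\le G\le\Theta\log R$ be an integer, and let $M\ge\log n$. Let $B$ be a $(\kappa',\kappa')$-robust system on $V$, indexed by $\F_2^{n'}$, with $\kappa'\ge C_3\Theta^2M$. Let $S\subseteq\F_2^{n'}$ be a subspace of dimension at most $M$. Then with probability at least $1-1/R$ over $\tau$,
\[
\rank B_{c^\top W_\tau+\mu}\ge G\qquad\text{for all }c\ne0\text{ and }\mu\in S .
\]
\end{lemma}

\begin{proof}
Put $\theta=100\Theta^2$ and $\Delta=2(1+\theta)M$. By Theorem~\ref{thm:ark} and Markov's inequality,
\[
\Pr_h[\der(h)<\Delta]\le2^{\Delta+1-c_0\kappa'}\le2^{-G}.
\]
A union bound for a random linear map $\F_2^G\to V$ gives a subspace $H$ of dimension $G$ in which every nonzero $h$ has $\der(h)\ge\Delta$. Identify $H$ with $\F_2^G$.

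Call $\tau$ \emph{bad} if the conclusion fails. For each bad $\tau$, fix $\lambda_\tau=c^\top W_\tau$ with $c\ne0$, an element $\mu_\tau\in S$ and a nonzero $h_\tau\in H$ such that
\begin{equation}\label{eq:kernel}
B_{\lambda_\tau}(h_\tau,\cdot)=B_{\mu_\tau}(h_\tau,\cdot).
\end{equation}

\paragraph{Lifting the kernel vectors.}
Let $\nu_i(h)$ list the values at $h$ of all multilinear monomials of degree at most $i$. Put $j=\lceil G/\theta\rceil$. The length of $\nu_j(h)$ is at most
\[
(\mathrm eG/j)^j\le\mathrm e\theta\cdot(\mathrm e\theta)^{G/\theta}\le272R^{2/3}\cdot R^{0.1}\le R .
\]
The expression $B_\lambda(h,\cdot)\otimes\nu_{j-1}(h)$ has degree at most $j$ in $h$. So there are linear maps $\Psi_\lambda$, depending linearly on $\lambda$, with
\[
\Psi_\lambda\nu_j(h)=B_\lambda(h,\cdot)\otimes\nu_{j-1}(h).
\]
For a set $\mathcal T$ of bad seeds, let $Y$ be the span of $\{\nu_j(h_\tau):\tau\in\mathcal T\}$. We prove by induction on $\dim Y$ that
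\begin{equation}\label{eq:ind}
\Pr[\tau\in\mathcal T]\le R^{-2}\dim Y.
\end{equation}
Since $\dim Y\le R$, this proves the lemma. If $Y=0$, then $\mathcal T$ is empty, so assume $Y\ne0$.

\paragraph{The lifted space expands.}
Let $s$ be the dimension of the span of $\{\nu_{j-1}(h_\tau):\tau\in\mathcal T\}$. Consider the standard monomials of the point set $\{h_\tau:\tau\in\mathcal T\}$ in a graded order. They are multilinear and closed under division. Exactly $\dim Y$ of them have degree at most $j$, and exactly $s$ have degree at most $j-1$. Each one of degree $j$ has $j$ divisors of degree $j-1$, and each such divisor has at most $G$ multiples of degree $j$. Hence
\[
\dim Y\le(1+G/j)s\le(1+\theta)s.
\]

Write $\Psi(Y')=\sum_\lambda\Psi_\lambda Y'$. Choose $s$ points $h_\tau$ whose vectors $\nu_{j-1}(h_\tau)$ are independent. They contribute independent subspaces of $\Psi(Y)$, each of dimension at least $\Delta$. Thus
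\[
\dim\Psi(Y)\ge\Delta s\ge2M\dim Y.
\]
On the other hand, $Z_0=\sum_{\mu\in S}\Psi_\mu Y$ has dimension at most $M\dim Y$.

\paragraph{The induction step.}
Choose a maximal subspace $Y_0\subseteq Y$ subject to
\[
\dim(Z_0+\Psi(Y_0))\le\dim Z_0+3R^2\dim Y_0 .
\]
Since $M>3R^2$, the two preceding bounds show that $Y_0\ne Y$. By maximality, the induced maps
\[
\Psi_\lambda:\ Y/Y_0\longrightarrow\Psi(Y)/(Z_0+\Psi(Y_0))
\]
satisfy the hypothesis of Lemma~\ref{lem:piece}. For $\tau\in\mathcal T$, equation \eqref{eq:kernel} gives $\Psi_{\lambda_\tau}\nu_j(h_\tau)\in Z_0$. So outside a set of seeds of probability at most $R^{-2}$, injectivity forces $\nu_j(h_\tau)\in Y_0$. Applying the induction hypothesis to the remaining seeds of $\mathcal T$ proves \eqref{eq:ind}.
\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Take $P_y$ from Lemma~\ref{lem:gr} with rank $\lfloor\log^4n\rfloor$ and error $1/n$. It has $n'\le\log^6n$ rows. Put $L=\lceil\log n/\log\log n\rceil$ and $g=\lfloor M/L\rfloor$. Then $g\le K\log\log n\le R$ and $gL\ge(1-o(1))M$.

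For $\sigma=(y,\tau_1,\dots,\tau_L)$, let $A_\sigma$ consist of the blocks $W_{\tau_1}P_y,\dots,W_{\tau_L}P_y$, padded with zero rows. The seed has length $O(\log n)$, and we pad it to a length $\ell\ge\log n$ that depends only on $n$.

We first prove (1). With probability at least $1-1/n$, the system $P_yB$ has the same forms as $B$. Fix such a $y$, and set
\[
\gamma=10^{-4},\qquad w=K/\gamma,\qquad G=\lceil2wg/\gamma^2\rceil .
\]
Then $G\le\Theta\log R$ for some $1\le\Theta=O(K^2)$, and $\Theta\le R^{1/3}$.

Let $B^{(i)}$ be the system given by the first $i$ blocks, indexed by $\F_2^{ig}$. Fix $\tau_1,\dots,\tau_{i-1}$. Let $(\zeta,\xi)$ be the optimal cover of $B^{(i-1)}$, and put $U=\{\xi\le\gamma\}$. By Lemma~\ref{lem:pot}, $\codim U\le wM/\gamma^2\le\kappa/2$. Hence $(P_yB)|_U$ is $(\kappa/2,\kappa/2)$-robust. For large $C_2$ we have $\kappa/2\ge C_3\Theta^2M$.

Apply Lemma~\ref{lem:offset} to this system, with $S$ the span of the rows of $W_{\tau_1},\dots,W_{\tau_{i-1}}$. With probability at least $1-1/R$ over $\tau_i$, the hypothesis of Lemma~\ref{lem:inc} holds, and so
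\[
\Phi_w(B^{(i)})\ge\Phi_w(B^{(i-1)})+(1-4\gamma)^2wg .
\]
When the step fails, the potential still does not decrease.

More than $\gamma L$ steps fail with probability at most $2^LR^{-\gamma L}=n^{-\Omega(1)}$. Otherwise $\Phi_w(B^{(L)})\ge(1-9\gamma)wgL$. For any $U'$ of codimension at most $K\log n\le\gamma wM$, Lemma~\ref{lem:pot} then gives
\[
\dim(A_\sigma B)|_{U'}\ge(1-9\gamma)gL-\gamma M\ge0.99M .
\]

For (2), take independent $a_1,\dots,a_{2\kappa}\in E$ and define $B_\lambda(u,v)=\sum_i(\lambda\cdot a_i)u_iv_i$ on $\F_2^{2\kappa}$. The maps $u\mapsto B_\lambda(u,u)$ run over all linear functionals, so $B$ is $(\kappa,\kappa)$-robust. Also $\dim B=2\kappa\le\log^4n$ and $\dim A_\sigma B\le\dim A_\sigma E$. Now apply (1).
\end{proof}

\subsection{Provenance of the techniques}

The potential $\Phi_w$ is an elementary form of Kempf's optimal destabilizing filtration \cite{Kem78}, and using its uniqueness to descend to the ground field is Kempf's idea. With a linear objective in place of the quadratic one, it would be a variant of Derksen's $G$-stable rank \cite{Der22}. The lifting in Lemma~\ref{lem:offset} is related to linearization methods in algebraic cryptanalysis \cite{KS99,CKPS00}.

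In Lemma~\ref{lem:count}, counting low-rank points through multiplicities of minors extends the univariate argument of \cite{GK16}, which is also used in \cite{CGZ26}. The tangent space step is classical; see \cite{CM21} for a related use. Exact regularization of polynomials appears in \cite{GT09}, and Doron and Goodman \cite{DG26} use a regularity lemma for quadratics to build affine extractors.

\section{Quadratic Extractors}

Let $1\le t\le(\log n)^c$, where $c>0$ is a sufficiently small constant. Choose a constant $\beta>0$ with $4n^{-c_2}\le2^{-\beta\ell}$, and take $\Gamma:[N]\times[D]\to\cube\ell$ from Theorem~\ref{thm:disp}. Then $n\le N\le\poly(n)$ and $D=O(1)$. Neither depends on $t$.

Take $\Br$ and $m_1,\dots,m_4$ from Lemma~\ref{lem:break}, with $T=tD$ and $b=12t\lceil\log N\rceil$. Define, in order,
\begin{align*}
M_0&=T(m_1+\dots+m_4), & r_0&=C_1M_0(6M_0/b)^5, & K&=r_0/\log n,\\
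\kappa&=\lceil C_2K^5\log n\rceil, & r_1&=\lceil\kappa+C_1\kappa(6\kappa/b)^5\rceil, & k_0&=8r_1 .
\end{align*}
We have $K\le(2t)^{O(1)}$ and $k_0\le(2t)^{O(1)}\log n$. For small $c$, it follows that $K\le(\log n)^{1/100}$ and $k_0\le\log^2n$. Let $A^{(a)}_\sigma$ be the condenser of Theorem~\ref{thm:cond} with parameter $K$ and output length $m_a$.

\begin{algorithm}[h]
\caption{The extractor $\Ext$, on input $x\in\F_2^n$}\label{alg}
\begin{enumerate}
\item For each $\sigma\in\cube\ell$, let $x_\sigma=(A^{(1)}_\sigma x,\dots,A^{(4)}_\sigma x)$.
\item For each $i\in[N]$, let $S_i(x)=\sum_{j\in[D]}\Br\big((i,j);x_{\Gamma(i,j)}\big)\bmod2$.
\item Output the majorities of $m$ disjoint groups of $\lfloor N/m\rfloor$ bits of $S(x)$.
\end{enumerate}
\end{algorithm}

\subsection{Reduction to NOBF sources}

\begin{theorem}\label{thm:nobf}
If $X$ is a quadratic source with $H_\infty(X)\ge k_0$, then $S(X)$ is $O(1/n)$-close to a convex combination of $(N^{0.1},t)$-NOBF sources.
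\end{theorem}

\begin{proof}
We begin with a simple form of the input reduction of \cite{CGG24}. Compose the generating map of $X$ with a uniformly random affine map from $\F_2^{k_0}$. This writes $X$ as a convex combination of quadratic sources $f(U_{k_0})$. By pairwise independence, their average collision probability is at most $2^{1-k_0}$. After discarding weight $2^{1-k_0/2}$, we may assume that $f(U_{k_0})$ has collision probability at most $2^{-k_0/2}$. Let $B$ be the system of $f$, so that $\dim B\le k_0^2\le\log^4n$.

In each case below we define \emph{good} seeds $\sigma$, of density at least $1-4n^{-c_2}$. An index $i$ is good if some $\Gamma(i,j)$ is good. By Theorem~\ref{thm:disp}, at most $N^{0.1}$ indices are not good. We show that for each nonempty set $I$ of at most $t$ good indices, the parity $\sum_{i\in I}S_i$ has bias at most
\begin{equation}\label{eq:bias}
2^{b/6}\cdot2^{-b/3}+2^{-M_0}\le2N^{-2t}.
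\end{equation}
Fact~\ref{fact:agm} then finishes the proof. Note that this parity is a sum of at most $T$ copies of $\Br$ with distinct advice, at least one of which uses a good seed. It depends on at most $M_0$ linear forms in $x$.

\paragraph{Robust case.}
Suppose that $B$ is $(\kappa,\kappa)$-robust. Call $\sigma$ good if $A^{(a)}_\sigma B$ is $(r_0,0.99m_a)$-robust for each $a\in[4]$. Theorem~\ref{thm:cond}(1) gives the required density.

Given $I$, let $F$ be the concatenation of the maps $A^{(a)}_{\Gamma(i,j)}f$ over $i\in I$, $j\in[D]$ and $a\in[4]$. It has at most $M_0$ coordinates. Apply Theorem~\ref{thm:structure} with parameters $M_0$ and $b/6$. We get a subspace $U$ of codimension at most $r_0$, and an affine map $\widehat F$ for each coset $\Omega$.

A linear functional that is constant on the image of $\widehat F$ is constant on $F(\Omega)$, so the corresponding bilinear form vanishes on $U$. For a good seed $\sigma$ used by the parity, the $a$-th block of $\widehat F$ belonging to $\sigma$ therefore has rank at least
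\[
\dim(A^{(a)}_\sigma B)|_U\ge0.99m_a.
\]
Lemma~\ref{lem:break} and Theorem~\ref{thm:structure}(2) give \eqref{eq:bias} on every coset, and hence on the whole space.

\paragraph{Non-robust case.}
Now suppose that $\dim B|_{U_0}<\kappa$ for some $U_0$ of codimension at most $\kappa$. Apply Theorem~\ref{thm:structure} to $f$ itself on each coset of $U_0$, with parameters $\kappa\ge M_0$ and $b/6$. This partitions $\F_2^{k_0}$ into at most $2^{r_1}$ affine subspaces $\Omega$. The partition does not depend on $I$, and we treat each part as a separate source.

The parts with $|f(\Omega)|<2^{k_0/4}$ together map into a set of size at most $2^{3k_0/8}$. By Cauchy--Schwarz, their total weight is at most $(2^{3k_0/8}\cdot2^{-k_0/2})^{1/2}\le1/n$. Discard them.

For each remaining part, the image of $\widehat F$ is a coset of a subspace $E$ of dimension at least $k_0/4\ge2\kappa$. Call $\sigma$ good for this part if $\dim A^{(a)}_\sigma E\ge0.99m_a$ for each $a\in[4]$. Theorem~\ref{thm:cond}(2) gives the required density. Lemma~\ref{lem:break} and Theorem~\ref{thm:structure}(2) again give \eqref{eq:bias}.
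\end{proof}

\subsection{Proof of the main theorem}

It remains to extract with majorities, following Viola \cite{Vio14}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\epsilon/(16m)$, let $t_0$ be the degree bound in Theorem~\ref{thm:half}, and put $t=mt_0=(m/\epsilon)^{O(1)}$.

Suppose first that $t>(\log n)^c$. For large $C$, the entropy $k$ is then above the threshold of Theorem~\ref{thm:cgz}. Since $(m/\epsilon)^C\le k\le n$, that theorem gives at least $m$ bits with error at most $\epsilon$.

Otherwise use Algorithm~\ref{alg}. It runs in time $\poly(n)$, and $k\ge k_0$ for large $C$. The error in Theorem~\ref{thm:nobf} is below $\epsilon/2$. So it suffices to show that the last step of the algorithm has error at most $\epsilon/2$ on every $(N^{0.1},t)$-NOBF source.

Fix $z\in\cube m$. If the $j$-th majority equals $z_j$, then among the good bits of group $j$, the number equal to $z_j$ minus the number of the others is at least $-N^{0.1}$. This event is a halfspace in the good bits. Its probability under the uniform distribution is at most
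\[
\tfrac12+O\big(N^{0.1}/\sqrt{N/m}\big)\le\tfrac12+\delta.
\]
Let $p_j\ge0$ be the polynomial that Theorem~\ref{thm:half} gives for it. The polynomials $p_j$ use disjoint sets of good bits, and their product has degree at most $t$. Hence
\[
\Pr[\text{output}=z]\le\E\prod_jp_j\le(\tfrac12+2\delta)^m\le2^{-m}(1+\epsilon/2).
\]
This holds for every $z$, so the output is $\epsilon/2$-close to uniform.
\end{proof}

\section{Open Directions}

The main remaining question for quadratic sources is to reach entropy $O(m+\log(n/\epsilon))$. Our last step uses only bounded independence, and each further order of independence costs $\Omega(\log n)$ entropy. A different last step seems necessary, already for affine sources.

We also do not know how to reach entropy $O(\log n)$ in degree three. Lowering the degree of a cubic map may require fixing quadratics as well as linear forms. The convexity in Section~\ref{sec:pot} comes from the common adapted basis of two flags, and we know of no analogue for such nonlinear restrictions.

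\begin{thebibliography}{DGJSV10}
\small
\bibitem[ACG+22]{ACG22} O.~Alrabiah, E.~Chattopadhyay, J.~Goodman, X.~Li and J.~Ribeiro. Low-degree polynomials extract from local sources. ICALP 2022.
\bibitem[AGM03]{AGM03} N.~Alon, O.~Goldreich and Y.~Mansour. Almost $k$-wise independence versus $k$-wise independence. \emph{Inform. Process. Lett.}, 2003.
\bibitem[BDT17]{BDT17} A.~Ben-Aroya, D.~Doron and A.~Ta-Shma. An efficient reduction from two-source to non-malleable extractors. STOC 2017.
\bibitem[CGG24]{CGG24} E.~Chattopadhyay, J.~Goodman and M.~Gurumukhani. Extractors for polynomial sources over $\F_2$. ITCS 2024.
\bibitem[CGL21]{CGL21} E.~Chattopadhyay, J.~Goodman and J.-J.~Liao. Affine extractors for almost logarithmic entropy. FOCS 2021.
\bibitem[CGZ26]{CGZ26} G.~Chandrasekaran, J.~Goodman and D.~Zuckerman. Quadratic extractors. arXiv:2611.07266.
\bibitem[CKPS00]{CKPS00} N.~Courtois, A.~Klimov, J.~Patarin and A.~Shamir. Efficient algorithms for solving overdefined systems of multivariate polynomial equations. EUROCRYPT 2000.
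\bibitem[CL22]{CL22} E.~Chattopadhyay and J.-J.~Liao. Extractors for sum of two sources. STOC 2022.
\bibitem[CM21]{CM21} A.~Cohen and G.~Moshkovitz. Structure vs.\ randomness for bilinear maps. arXiv:2102.04657.
\bibitem[CZ19]{CZ19} E.~Chattopadhyay and D.~Zuckerman. Explicit two-source extractors and resilient functions. \emph{Ann. of Math.}, 2019.
\bibitem[Der22]{Der22} H.~Derksen. The $G$-stable rank for tensors and the cap set problem. \emph{Algebra Number Theory}, 2022.
\bibitem[DG26]{DG26} D.~Doron and J.~Goodman. Low-error extractors. arXiv:2612.49346.
\bibitem[DGJSV10]{DGJSV10} I.~Diakonikolas, P.~Gopalan, R.~Jaiswal, R.~Servedio and E.~Viola. Bounded independence fools halfspaces. \emph{SIAM J. Comput.}, 2010.
\bibitem[DGW09]{DGW09} Z.~Dvir, A.~Gabizon and A.~Wigderson. Extractors and rank extractors for polynomial sources. \emph{Comput. Complexity}, 2009.
\bibitem[Ful98]{Ful98} W.~Fulton. \emph{Intersection Theory}, second edition. Springer, 1998.
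\bibitem[GK16]{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 2016.
\bibitem[GR08]{GR08} A.~Gabizon and R.~Raz. Deterministic extractors for affine sources over large fields. \emph{Combinatorica}, 2008.
\bibitem[GT09]{GT09} B.~Green and T.~Tao. The distribution of polynomials over finite fields, with applications to the Gowers norms. \emph{Contrib. Discrete Math.}, 2009.
\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 2009.
\bibitem[Kem78]{Kem78} G.~Kempf. Instability in invariant theory. \emph{Ann. of Math.}, 1978.
\bibitem[KS99]{KS99} A.~Kipnis and A.~Shamir. Cryptanalysis of the HFE public key cryptosystem by relinearization. CRYPTO 1999.
\bibitem[Lam24]{Lam24} A.~Lampert. Slice rank and analytic rank for trilinear forms. arXiv:2404.19704.
\bibitem[Li16]{Li16} X.~Li. Improved two-source extractors, and affine extractors for polylogarithmic entropy. FOCS 2016.
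\bibitem[Li17]{Li17} X.~Li. Improved non-malleable extractors, non-malleable codes and independent source extractors. STOC 2017; arXiv:1608.00127.
\bibitem[Li23]{Li23} X.~Li. Two source extractors for asymptotically optimal entropy, and (many) more. FOCS 2023; arXiv:2303.06802.
\bibitem[Vio14]{Vio14} E.~Viola. Extractors for circuit sources. \emph{SIAM J. Comput.}, 2014.
\bibitem[Zuc07]{Zuc07} D.~Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. \emph{Theory Comput.}, 2007.
\end{thebibliography}

\appendix
\section{Additional Proofs}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:cb}]
Put $\epsilon_0=\epsilon/(4t)$ and $d_0=\lceil C'(a+\log(n/\epsilon_0))\rceil$ for a large constant $C'$. Let $\CB_1$ be the correlation breaker of Theorem~\ref{thm:li} with seed length $d_0$, error $\epsilon_0$ and output length $d_1=\Omega(d_0)$, where $d_1\le d_0$. By \cite{GUV09}, there is an explicit strong seeded extractor $E:\cube d\times\cube{d_1}\to\cube{d_0}$ for min-entropy $2d_0$ with error $\epsilon_0$.

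On input $(X,Y,\alpha)$, let $S_0$ be the first $d_0$ bits of $Y$. For $i=1,\dots,t$, compute
\[
R_i=\CB_1(X,S_{i-1},\alpha),\qquad S_i=E(Y,R_i).
\]
Output the first bit of $S_t$.

Use the superscript $j$ for the run on $(X^j,Y^j,\alpha^j)$. Let $Z_i$ list all $S^j_{i'-1}$ and $R^j_{i'}$ with $1\le i'\le i$ and $0\le j\le t$. We show by induction that $S^0_i$ is $4i\epsilon_0$-close to uniform given $Z_i$ and $S^1_i,\dots,S^i_i$. The case $i=0$ is immediate, and the case $i=t$ proves the corollary.

Each variable we condition on is, given the earlier ones, a function of the $X^j$ alone or of the $Y^j$ alone. So the two sides stay independent. We reveal $O(t^2d_0)$ bits in total. Hence, for large $C$, the source in each application of $\CB_1$ or $E$ has min-entropy at least $2d_0$ except with probability $\epsilon_0$. Both objects are strong, so their error is the average over the seeds of a quantity in $[0,1]$. Using a seed that is $\delta$-close to uniform therefore adds at most $\delta$ to the error.

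For the induction step, condition on $Z_{i-1}$ and $S^1_{i-1},\dots,S^{i-1}_{i-1}$. Next condition on $R^1_i,\dots,R^{i-1}_i$. These depend only on the $X$ side, so they do not affect $S^0_{i-1}$. Apply $\CB_1$ against run $i$. It shows that $R^0_i$ is $(4i-2)\epsilon_0$-close to uniform given also $R^i_i$, $S^0_{i-1}$ and $S^i_{i-1}$. Now $R^0_i$ depends only on the $X$ side, so we may reveal the remaining $S^j_{i-1}$, and then $S^1_i,\dots,S^i_i$.

Finally, apply $E$. It shows that $S^0_i$ is $4i\epsilon_0$-close to uniform given all of the above and $R^0_i$. Now $S^0_i$ depends only on the $Y$ side, so we may reveal the remaining $R^j_i$. This completes the induction.
\end{proof}

\end{document}
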